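\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\HSC}{HSC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nm}[1]{\left\|#1\right\|}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[L\'evy--Gromov inequalities]{L\'evy--Gromov isoperimetric inequalities for positive holomorphic sectional curvature}
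\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\omega_g)$ be a compact K\"ahler manifold of dimension $n\geq2$ with holomorphic sectional curvature $\geq2$. We show that its isoperimetric profile is at least that of the round $2n$-sphere with Ricci curvature $c_0$, where $c_0>0$ is a universal constant. This is optimal up to a universal factor for every dimension and every volume, and it gives a dimension-free logarithmic Sobolev inequality. For $n=2$ we determine the optimal lower bound, which is the profile of the round $4$-sphere of curvature $8/9$, and we prove the optimal critical Sobolev inequality.
\end{abstract}

\maketitle

\section{Introduction}

Much of analysis under positive Ricci curvature follows from one geometric statement. The inequality of L\'evy and Gromov \cite{Gro80} says that a closed $m$-manifold with $\Ric(g)\geq(m-1)g$ has a normalized isoperimetric profile no smaller than that of the unit sphere. By symmetrization it yields the Lichnerowicz estimate, sharp Sobolev inequalities \cite{Ili83} and heat kernel bounds \cite{BBG85}. Its dimension-free form is due to Bakry and Ledoux \cite{BL96}. We ask whether such an inequality holds when Ricci curvature is replaced by holomorphic sectional curvature.\\

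In what follows $(M,\omega_g)$ is a connected closed K\"ahler manifold of complex dimension $n\geq2$. We denote by $\HSC(X)$ the sectional curvature of the plane spanned by $X$ and $JX$, and we normalize $\omega_{\FS}$ by $\HSC\equiv2$. All integrals and norms refer to the \emph{normalized} volume measure $\mu$. The perimeter $P(E)$ of a Borel set is the infimum of $\liminf\int_M|\nabla f_i|$ over smooth functions $f_i:M\to[0,1]$ converging to $1_E$ in $L^1$. The isoperimetric profile is
\[
I_M(v)=\inf\{P(E)\ |\ \mu(E)=v\}=I_M(1-v).
\]
We also set
\begin{equation}\label{Lambda}
\Lambda_n(v):=n\bigl(v^{-1/n}-1\bigr)\geq\log\frac1v .
\end{equation}

Positive holomorphic sectional curvature does not imply nonnegative Ricci curvature, and it occurs on every rational surface \cite{Hit75,Zha26}. Nevertheless, $\HSC\geq2$ implies a sharp diameter bound \cite{Tsu57} and a sharp volume bound \cite{DS26}. Wang and Yang \cite{WY25} obtained the first eigenvalue bound under this hypothesis, and Fan, Wang and Yang \cite{FWY26} proved its optimal form
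\begin{equation}\label{FWY}
\lambda_1\geq4 .
\end{equation}
On the other hand, the Sobolev inequalities for K\"ahler manifolds in \cite{BM21,CWW26,GPSS23} require a Ricci bound or an entropy bound for the volume form. Our main result is a L\'evy--Gromov inequality under $\HSC\geq2$ alone.

\begin{thm}\label{MainTheoremA}
There are universal constants $c,c_0>0$, independent of the dimension, with the following property. If $(M,\omega_g)$ is a compact K\"ahler manifold of dimension $n\geq2$ with $\HSC\geq2$, then
\begin{equation}\label{main-estimate}
I_M(v)\geq c\,v\sqrt{\Lambda_n(v)}\qquad\text{for }0<v\leq\tfrac12,
\end{equation}
and $I_M$ is bounded below by the profile of the round $2n$-sphere with Ricci curvature $c_0$. Conversely, for every $n\geq2$ and $0<v\leq\frac12$ there is such a manifold with $I_M(v)\leq5v\sqrt{\Lambda_n(v)}$.
\end{thm}

\noindent By \eqref{Lambda}, this contains the Gaussian isoperimetric inequality $I_M(v)\geq cv\sqrt{\log(1/v)}$. It also gives the following.

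\begin{cor}\label{Corollary}
If $\HSC\geq2$, then for every smooth $u\not\equiv0$ and every $2<q\leq\frac{2n}{n-1}$,
\[
\nm{u}_{L^q}^2\leq\nm{u}_{L^2}^2+\frac{q-2}{c_0}\nm{\nabla u}_{L^2}^2,
\qquad
\int_Mu^2\log\frac{u^2}{\nm{u}_{L^2}^2}\leq\frac2{c_0}\int_M|\nabla u|^2 .
\]
\end{cor}

For surfaces we find the exact answer. The comparison space is a round sphere, although the $4$-sphere is not K\"ahler.

\begin{thm}\label{MainTheoremB}
Let $(M,\omega_g)$ be a compact K\"ahler surface with $\HSC\geq2$. Then $I_M$ is bounded below by the profile of the round $4$-sphere of sectional curvature $8/9$. That is,
\begin{equation}\label{surface-estimate}
I_M\left(\frac{2+3z-z^3}{4}\right)\geq\frac{(1-z^2)^{3/2}}{\sqrt2}\qquad\text{for }-1<z<1.
\end{equation}
For each $z$, the right-hand side is the infimum of the left-hand side over all such surfaces.
\end{thm}

\noindent This sphere has first eigenvalue $32/9<4$, so the next result does not follow by symmetrization.

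\begin{thm}\label{MainTheoremC}
Let $(M,\omega_g)$ be a compact K\"ahler surface with $\HSC\geq2$. Then
\begin{equation}\label{sobolev}
\nm{u}_{L^4}^2\leq\nm{u}_{L^2}^2+\frac12\nm{\nabla u}_{L^2}^2
\end{equation}
for every smooth $u$, and the constant $\frac12$ is optimal in this class.
\end{thm}

\noindent Linearizing \eqref{sobolev} at $u=1$ recovers \eqref{FWY} for surfaces. For $n\geq3$ we do not determine the optimal profile or the optimal Sobolev constant, and we do not estimate $c$ numerically.\\

The usual proofs of the L\'evy--Gromov inequality control the volume element along single geodesics, which is not possible here. We take two ingredients from \cite{FWY26}: a pair of divergence identities, and the idea of applying them to the solution of a nonlinear equation with prescribed divergence. There the equation is the $4$-Laplace equation and the weights are powers of the gradient. Here the two identities carry independent weights, and both the weights and the equation are built from the function or set under study. The weights were suggested by the one-dimensional densities in Lemma \ref{examples}, which are the needles of \cite{KLS95} for a moment polytope. No localization theorem is used in the proofs.

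\section{Background materials and lemmas}\label{sec-background}

Let $U$ be a smooth real function and $\rho=|\nabla U|$. On $\{\rho>0\}$ set $N=\nabla U/\rho$ and $A=\rho^{-1}\nabla^2U$, viewed as a symmetric endomorphism. Define functions $x,y,a,\tau$ and vector fields $\gamma,\sigma$ orthogonal to $N$ and $JN$ by
\[
AN=xN+yJN+\gamma,\qquad A(JN)=yN+aJN-J\sigma,\qquad \tr A=x+a+\tau .
\]
Then $\nabla\log\rho=AN$ and $\Div N=a+\tau$. We use the vector fields
\[
X_1:=aN-yJN,\qquad X_2:=\tau N-\gamma+\sigma .
\]

\begin{lemma}\label{divergence-lemma}
Suppose that $\HSC\geq H$. For smooth functions $w_1,w_2\geq0$ on an open subset of $\{\rho>0\}$,
\begin{equation}\label{weighted}
\begin{aligned}
\Div(w_1X_1+w_2X_2)\leq{}&-Hw_1+(w_1+2w_2)a\tau+\frac{n-2}{n-1}w_2\tau^2\\
&+aN(w_1)+\tau N(w_2)-\cE,
\end{aligned}
\end{equation}
where
\[
\cE=y\,(JN)(w_1)+w_1\bigl(|\sigma|^2+3\la\gamma,\sigma\ra\bigr)+2w_2\la\sigma,\sigma-\gamma\ra+\la\nabla w_2,\gamma-\sigma\ra .
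\]
If $w_1,w_2$ are functions of $\rho$ with $w_1'\geq0$ and $\rho w_2'=w_1+2w_2$, then $\cE\geq0$.
\end{lemma}

\begin{proof}
Let $B=\frac12(A-JAJ)$. Then $2BN=(x+a)N+\gamma-\sigma$, so $X_2=(\tr A)N-2BN$. In our notation, the two identities of \cite[Lemma 2.1]{FWY26} for the closed form $dU$ read
\begin{align*}
\rho^{-4}\Div(\rho^4X_1)&=-\HSC(N)+a\tr A+3\la JAN,AJN\ra-|AJN|^2,\\
\rho^{-2}\Div(\rho^2X_2)&=(\tr A)^2-2|B|^2 .
\end{align*}
We have $\la JAN,AJN\ra=ax-y^2-\la\gamma,\sigma\ra$ and $|AJN|^2=y^2+a^2+|\sigma|^2$. The block of $B$ orthogonal to $N,JN$ has size $2n-2$ and trace $\tau$. Since $B$ commutes with $J$, it follows that
\[
2|B|^2\geq(x+a)^2+2|\gamma-\sigma|^2+\frac{\tau^2}{n-1}.
\]
Finally, $\la\nabla\log\rho,X_1\ra=ax-y^2$ and $\la\nabla\log\rho,X_2\ra=x\tau-\la\gamma,\gamma-\sigma\ra$. Hence
\begin{align*}
\Div X_1&=-\HSC(N)+a\tau-|\sigma|^2-3\la\gamma,\sigma\ra,\\
\Div X_2&\leq2a\tau+\frac{n-2}{n-1}\tau^2+2\la\sigma,\gamma-\sigma\ra .
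\end{align*}
The product rule gives \eqref{weighted}. Under the last hypothesis,
$\cE=\rho w_1'y^2+w_1|\gamma+\sigma|^2+2w_2|\gamma-\sigma|^2$.
\end{proof}

\begin{lemma}\label{existence}
Let $\kappa>0$ be a function on $M\times[0,\infty)$ which is smooth in the base point and in $\rho^2$. Assume that, for some $q\geq2$ and $C>0$,
\[
0\leq\rho\,\partial_\rho\kappa\leq C\kappa,\qquad|\nabla^M\kappa|\leq C\kappa,\qquad C^{-1}\leq\kappa\,(1+\rho)^{2-q}\leq C.
\]
For each bounded $h$ with $\int_Mh=0$, the equation $\Div\bigl(\kappa(\cdot,|\nabla U|)\nabla U\bigr)=h$ has a unique weak solution of mean zero. It is bounded in some $C^{1,\alpha}$ in terms of $\sup|h|$ and the fixed data. It lies in $C^{2,\alpha'}$ for some $\alpha'>0$ if $h$ is H\"older continuous, and it is smooth if $h$ is smooth.
\end{lemma}

\begin{proof}
Let $\Phi(\cdot,\rho)=\int_0^\rho\kappa(\cdot,s)s\,ds$. The functional $\int_M(\Phi(\cdot,|\nabla U|)+hU)$ is coercive and strictly convex on the mean-zero functions in $W^{1,q}$. This gives existence and uniqueness. The equation is nondegenerate and has standard $q$-growth, so the $L^\infty$ and $C^{1,\alpha}$ estimates of \cite[Chapter 4]{LU68} and \cite{Tol84} apply. Schauder theory gives the rest.
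\end{proof}

\begin{lemma}\label{critical}
Let $U$ be smooth. Let $W$ be a smooth vector field on $\{\rho>0\}$ with $|W|\leq C\rho$ and $\Div W\leq\phi$, where $\phi$ is bounded. Then $\int_{\{\rho>0\}}\phi\geq0$.
\end{lemma}

\begin{proof}
Let $\chi=\chi(\rho)$ increase from $0$ at $\rho=\delta$ to $1$ at $\rho=2\delta$, with $|\chi'|\leq2/\delta$. Then
\[
\int_M\chi\phi\geq-\int_M\la W,\nabla\chi\ra\geq-4C\sup|\nabla^2U|\cdot\mu\{\delta<\rho<2\delta\},
\]
and the right-hand side tends to zero with $\delta$.
\end{proof}

\noindent Recall also that $\nabla^2U=0$ almost everywhere on $\{\rho=0\}$. From now until the end of Section \ref{sec-proofs}, $C$ and the constants in $O(\cdot)$ are universal.

\begin{lemma}\label{poisson}
If $\HSC\geq2$ and $\Div\nabla U=h$, then $\int_M(|\nabla\rho|^2+\rho^2)\leq C\int_Mh^2$.
\end{lemma}

\begin{proof}
Take $w_1=w_2=\rho^2$ in \eqref{weighted}. Then
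\[
\cE=\rho^2\bigl(2y^2+3|\sigma|^2-\la\gamma,\sigma\ra+2|\gamma|^2\bigr)\geq\rho^2(y^2+|\gamma|^2).
\]
Since $x=h/\rho-a-\tau$,
\[
3a\tau+\tau^2+2x(a+\tau)=-(2a^2+a\tau+\tau^2)+2(a+\tau)\frac h\rho\leq-\frac{x^2}C+C\frac{h^2}{\rho^2}.
\]
Now apply Lemma \ref{critical}, using $|\nabla\rho|^2=\rho^2(x^2+y^2+|\gamma|^2)$.
\end{proof}

\section{A capacity inequality}\label{sec-capacity}

The dependence on the dimension and on the volume in Theorem \ref{MainTheoremA} comes from the next proposition.

\begin{prop}\label{capacity}
Suppose that $\HSC\geq2$. If $u$ is Lipschitz and $0<v<\mu\{|u|>1\}$, then
\begin{equation}\label{capacity-inequality}
v\Lambda_n(v)\leq C\int_M\bigl(|\nabla u|^2+u^2\bigr).
\end{equation}
\end{prop}

\begin{proof}
By approximation we may assume that $u$ is smooth. Choose a smooth $f:M\to[0,1]$ supported in $\{|u|>1\}$ with $\int_Mf=v$. Let $K\geq1$ and $0<\eps_0\leq\frac14$ be constants to be fixed below. Until $K$ is fixed, $C$ does not depend on it. Rescale the metric so that
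\[
\HSC\geq H:=K^3\eps_0 .
\]

\smallskip\noindent\emph{Step 1. The equation and the weights.}
Put $\eps=\eps_0+u^2$. For $s\geq0$ define
\begin{gather*}
t=\frac1{n(s^2+\eps)},\qquad L=1+t,\qquad\beta=\frac tL,\qquad\zeta=\frac{s^2}{s^2+\eps},\qquad\eta=\beta\zeta,\\
r=1+(2n-1)\eta,\qquad T=1+2n\beta,\qquad\zeta'=1-\zeta,\qquad\eta'=1-\eta .
\end{gather*}
Thus $1+3\eta\leq r\leq T$ and $\eta'\geq\max\{\zeta',1-\beta\}$. Let $t_0,L_0,\beta_0,T_0$ be the values at $s=0$, $\eps=\eps_0$. They are upper bounds for $t,L,\beta,T$. We assume until Step 4 that
\begin{equation}\label{smallness}
\Theta v\leq1,\qquad\text{where }\Theta:=T_0^9L_0^n .
\end{equation}
We shall need the bounds
\begin{equation}\label{elementary}
T^9L^{2-n}\leq C,\qquad L^n/\eta'\leq2L_0^n,\qquad\eps_0^2\geq\eps_0^2L_0^{2-n}\geq v .
\end{equation}
For the first, $T\leq5$ when $n=2$, and $L^{2-n}=(1-\beta)^{n-2}\leq\exp(-n\beta/3)$ when $n\geq3$. For the second, $\eta'\geq\frac12$ when $t\leq1$. When $t\geq1$ we use $\eta'\geq\zeta'\geq t/t_0$ to get $L/\eta'\leq2t_0$. The third follows from $1/\eps_0=n\beta_0L_0\leq T_0L_0$ and \eqref{smallness}.

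Since $s\partial_s\log(sL^{1/3})=1-\frac23\eta\geq\frac13$, the relation
\[
\rho=sL^{1/3}
\]
defines $s^2$ as a smooth function of $\rho^2$ and $\eps$. Lemma \ref{existence} applies to $\kappa=L^{2/3-n}$ with $q=2$. It gives a smooth $U$ such that $F=\kappa\nabla U$ satisfies
\begin{equation}\label{equation}
\Div F=h:=f-v,\qquad F=GN,\qquad G=sL^{1-n}.
\end{equation}
From now on $s,t,L,\dots$ are functions on $M$. We choose
\[
w_2=s^2L^{2-n},\qquad w_1=rw_2,\qquad\text{so that}\quad w_2/G^2=L^n .
\]

\smallskip\noindent\emph{Step 2. The weighted divergence.}
On $\{\rho>0\}$ let $D=\nabla\log s$ and $\vartheta=\nabla\eps/(s^2+\eps)$. Then
\[
\nabla\log L=-2\eta D-\beta\vartheta,\qquad\nabla\eta=2\eta(1-2\zeta+\eta)D-\eta(2-\beta)\vartheta .
\]
Consequently,
\begin{equation}\label{gradients}
\begin{aligned}
AN&=(1-\tfrac23\eta)D-\tfrac13\beta\vartheta,&\qquad\nabla\log G&=pD+(n-1)\beta\vartheta,\\
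\nabla w_2&=w_2\bigl(mD+O(T|\vartheta|)\bigr),&\nabla w_1&=w_2\bigl(\alpha D+O(T^2|\vartheta|)\bigr),
\end{aligned}
\end{equation}
where $p=1+2(n-1)\eta=r-\eta$, $m=2+2(n-2)\eta=r+1-3\eta$, and
\[
\alpha=rm+2(r-1)(1-2\zeta+\eta)=r^2-2r+(r+2)\eta'+4(r-1)\zeta' .
\]
The first expression shows that $\alpha\leq3r^2$. Equation \eqref{equation} becomes
\begin{equation}\label{normal}
p\la D,N\ra=\frac hG-a-\tau-(n-1)\beta\la\vartheta,N\ra .
\end{equation}
Substitute this into \eqref{weighted}. The terms quadratic in $(a,\tau)$ add up to $-w_2Q/p$, where
\[
Q=(\alpha a+m\tau)(a+\tau)-p\Bigl((r+2)a\tau+\frac{n-2}{n-1}\tau^2\Bigr)=\alpha a^2+\alpha_1a\tau+k\tau^2,
\]
with $\alpha_1=3\eta'-2r+4(r-1)\zeta'$ and $k=\frac n{n-1}\in(1,2]$. Using $(k-1)r=2k-(k+1)\eta'$, we compute
\begin{align*}
4k\alpha-\alpha_1^2&=\eta'(8r+8k-9\eta')+8(r-1)\zeta'\bigl(2k+2-3\eta'+2(r-1)\zeta\bigr)\\
&\geq7\eta'+16\zeta\zeta'(r-1)^2 .
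\end{align*}
So $Q$ is positive definite, and its trace is at most $5r^2$. Its least eigenvalue is at least its determinant divided by its trace. Therefore
\begin{equation}\label{definite}
\alpha\geq\frac78\eta',\qquad Q\geq\frac{\eta'}{3T^2}(a^2+\tau^2),\qquad Q\geq\frac\zeta{25}(a^2+\tau^2)\ \text{ if }\zeta'\geq\frac14 .
\end{equation}

Next we estimate $\cE$. Put $m_*=m/(1-\frac23\eta)$. Then $r\leq m_*\leq3r+3$; the lower bound holds because
\[
m-r(1-\tfrac23\eta)=1-3\eta+\tfrac23r\eta\geq1-\tfrac73\eta+2\eta^2>0.
\]
By \eqref{gradients},
\[
\frac{\cE}{w_2}\geq\alpha y^2+\Bigl[(r+2)|\sigma|^2+(3r-2-m_*)\la\gamma,\sigma\ra+m_*|\gamma|^2\Bigr]-CT^2|\vartheta|(|y|+|\gamma|+|\sigma|).
\]
The bracket is affine in $m_*$. At $m_*=r$ it has determinant $4r-1$ and trace $2r+2$. At $m_*=3r+3$ it is at least $3|\sigma|^2-5\la\gamma,\sigma\ra+6|\gamma|^2$. Hence it is always at least $\frac12(|\gamma|^2+|\sigma|^2)$.

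We have shown that
\begin{align*}
\Div(w_1X_1+w_2X_2)\leq{}&-Hw_1-w_2\Bigl(\frac Qp+\alpha y^2+\frac12|\gamma|^2+\frac12|\sigma|^2\Bigr)\\
&+CT^3w_2\Bigl(\frac{|h|}G+|\vartheta|\Bigr)(|a|+|\tau|+|y|+|\gamma|+|\sigma|).
\end{align*}
By \eqref{definite}, $p\leq T$ and Young's inequality, the right-hand side is at most
\[
-Hw_1-\frac{w_2Q}{2p}+\frac{CT^9}{\eta'}\bigl(L^nh^2+w_2|\vartheta|^2\bigr).
\]
Since $\eta'\geq\eps/(s^2+\eps)$ and $|\nabla\eps|^2\leq4\eps|\nabla u|^2$, \eqref{elementary} gives
\begin{equation}\label{theta}
\frac{T^9}{\eta'}w_2|\vartheta|^2\leq T^9L^{2-n}\frac{|\nabla\eps|^2}{\eps}\leq C|\nabla u|^2 .
\end{equation}
Moreover $h^2\leq f+v^2$. On $\supp f$ we have $t\leq1/n$, so $T^9L^n/\eta'\leq C$ there. Everywhere, $T^9L^nv^2/\eta'\leq2\Theta v^2\leq2v$. Thus
\begin{equation}\label{step-two}
\Div(w_1X_1+w_2X_2)\leq-Hw_1-\frac{w_2Q}{2p}+C\bigl(f+v+|\nabla u|^2\bigr).
\end{equation}

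\smallskip\noindent\emph{Step 3. A flux term.}
Choose a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[4,\infty)$, with $|\chi'|\leq1$. Set
\[
\lambda=K\chi\Bigl(\frac{s^2+\eps}{\eps_0}\Bigr),\qquad W=w_1X_1+w_2X_2-\lambda F .
\]
Let $\Omega'=\{s^2+\eps>2\eps_0\}$ and $\Omega=\{2\eps_0<s^2+\eps<4\eps_0\}$. Since $\lambda=K$ on $\supp f$,
\[
-\Div(\lambda F)=-Kf+\lambda v-GN(\lambda).
\]
The last term vanishes outside $\Omega$. On $\Omega$ we have $f=0$, $\zeta'\geq\frac14$ and $|N(\lambda)|\leq4K|\la2\zeta D+\vartheta,N\ra|$. By \eqref{normal} and $(n-1)\eta\leq p$,
\[
G|N(\lambda)|\leq CK\Bigl(\frac{G\zeta|a+\tau|}p+G|\vartheta|+v\Bigr)
\leq\frac{w_2Q}{2p}+Tw_2|\vartheta|^2+CKv+\frac{CK^2}{pL^n}.
\]
Here we used the last bound in \eqref{definite}, $G^2/w_2=L^{-n}$ and $p\leq T$. With \eqref{theta} and \eqref{step-two}, this yields
\begin{equation}\label{step-three}
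\Div W\leq-Hw_1-Kf+C\bigl(f+v+|\nabla u|^2\bigr)+CKv\,1_{\Omega'}+\frac{CK^2}{pL^n}1_\Omega .
\end{equation}

We claim that the sum of the last two terms is at most $Hw_1+Hu^2$ if $K$ exceeds a universal constant. It suffices to consider points of $\Omega'$.

Suppose first that $u^2\leq\eps_0/2$. Then $s^2\geq\eps_0/2$ and $\zeta\geq\frac14$. By \eqref{elementary},
\[
Hw_1\geq\tfrac12K^3\eps_0^2L_0^{2-n}\geq\tfrac12K^3v .
\]
On $\Omega$ we also have $pL\geq n\eta L\geq nt/4\geq1/(16\eps_0)$. As $r\geq p$, it follows that
\[
Hw_1\geq\frac12K^3\eps_0^2\,\frac{(pL)^2}{pL^n}\geq\frac{K^3}{512\,pL^n}.
\]
Suppose next that $u^2>\eps_0/2$. Then $Hu^2\geq\frac12K^3\eps_0^2\geq\frac12K^3v$. On $\Omega$ we have $1/(4\eps_0)\leq nt\leq TL$, and therefore $L^{-n}\leq16\eps_0^2T^2L^{2-n}\leq C\eps_0^2$. The claim follows in both cases.

\smallskip\noindent\emph{Step 4. Conclusion.}
For large $K$ we have obtained, on $\{\rho>0\}$,
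\[
\Div W\leq-(K-C)f+Cv+C|\nabla u|^2+Hu^2 .
\]
Almost everywhere on $\{\rho=0\}$ we have $h=0$, hence $f=v$ and $|u|>1$. The right-hand side is nonnegative at such points, because $H\geq K^3v$. Lemma \ref{critical} now gives
\[
(K-2C)v\leq C\int_M|\nabla u|^2+H\int_Mu^2 .
\]
Fix a universal $K\geq2C+1$ for which Step 3 holds. Returning to the original metric replaces $|\nabla u|^2$ by $\frac H2|\nabla u|^2$. Hence
\begin{equation}\label{step-four}
v\leq C\eps_0\int_M\bigl(|\nabla u|^2+u^2\bigr)
\end{equation}
whenever $\eps_0\leq\frac14$ and \eqref{smallness} holds. With $C_1=1+3^9$, we have
\[
\Theta\leq\bigl((1+2\beta_0)^9L_0\bigr)^n\leq(1+C_1t_0)^n .
\]
If $\Lambda_n(v)\geq4C_1$, take $\eps_0=C_1/\Lambda_n(v)$. Then $1+C_1t_0=v^{-1/n}$, so \eqref{smallness} holds, and \eqref{step-four} is the desired inequality. If $\Lambda_n(v)<4C_1$, then \eqref{capacity-inequality} follows from $v\leq\int_Mu^2$.
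\end{proof}

\section{Proof of the main theorem}\label{sec-proofs}

\begin{proof}[Proof of the lower bounds in Theorem \ref{MainTheoremA}]
We pass from capacity to perimeter by an argument in the spirit of Buser and Ledoux \cite{Bus82,Led94}, with Lemma \ref{poisson} in place of a pointwise gradient estimate. Let $\mu(E)=v\leq\frac12$, let $f:M\to[0,1]$ be smooth, and put $h=f-\int_Mf$. If $f$ is close enough to $1_E$ in $L^1$, then
\[
\frac v3\leq\int_Mfh=\int_Mh^2\leq v .
\]
Solve $\Div\nabla U=h$. By Lemma \ref{poisson}, $\int_M(|\nabla\rho|^2+\rho^2)\leq Cv$.

Let $0<\theta<1$ and $b>0$. If $\mu\{\rho>b\}>\theta v$, then Proposition \ref{capacity} for $u=\rho/b$ gives
\[
\theta v\Lambda_n(v)\leq\theta v\Lambda_n(\theta v)\leq C_2v/b^2
\]
with a universal $C_2$. We choose $b^2=2C_2/(\theta\Lambda_n(v))$, so that $\mu\{\rho>b\}\leq\theta v$. Let $\chi=\chi(\rho)$ increase from $0$ at $\rho=b$ to $1$ at $\rho=2b$, with $|\chi'|\leq2/b$. Then
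\begin{align*}
\frac v3\leq\int_Mfh&=-\int_M(1-\chi)\la\nabla f,\nabla U\ra+\int_Mf\Div(\chi\nabla U)\\
&\leq2b\int_M|\nabla f|+\int_{\{\rho>b\}}\bigl(|h|+4|\nabla\rho|\bigr)
\leq2b\int_M|\nabla f|+C\sqrt\theta\,v .
\end{align*}
Fix a universal $\theta$ with $C\sqrt\theta\leq\frac16$. Letting $f\to1_E$, we get $P(E)\geq v/(12b)$. This is \eqref{main-estimate}.

It remains to compare with the sphere. Consider a cap of radius $\varphi\leq\pi/2$ and measure $v$ in the unit sphere $\mathbb S^{2n}$. We have
\[
\int_0^\varphi\sin^{2n-1}\xi\,d\xi=\sin^{2n}\varphi\int_0^1\frac{\xi^{2n-1}\,d\xi}{\sqrt{1-\xi^2\sin^2\varphi}} .
\]
The last integral increases with $\varphi$, so $v\leq\sin^{2n}\varphi$. By Jensen's inequality it is at least $\frac1{2n}(1-\frac n{n+1}\sin^2\varphi)^{-1/2}$. Therefore
\[
\frac{I_{\mathbb S^{2n}}(v)}v\leq2n\Bigl(\frac1{\sin^2\varphi}-\frac n{n+1}\Bigr)^{1/2}\leq2\sqrt{n(\Lambda_n(v)+1)}\leq4\sqrt{n\Lambda_n(v)} .
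\]
Thus $I_M$ dominates the profile of every round $2n$-sphere of radius at least $4\sqrt n/c$, and we may take $c_0=c^2/16$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary}]
Let $S$ be the sphere in Theorem \ref{MainTheoremA}. Since $I_M\geq I_S$, the radial rearrangement of $|u|$ on $S$ has the same $L^q$ norms as $u$ and no larger Dirichlet energy, by the coarea argument of \cite{Ili83}. On $S$ the first inequality holds with $\lambda_1(S)\geq c_0$ in place of $c_0$ \cite{Bec93}. The second inequality is the limit of the first as $q\downarrow2$.
\end{proof}

\section{Sharp inequalities on K\"ahler surfaces}\label{sec-surfaces}

In this section $n=2$, and we rescale the metric so that $\HSC\geq1$. We use vector fields $GN$, where $G$ is defined by one of the relations
\begin{equation}\label{two-fluxes}
G^3+3G=\rho^3\qquad\text{or}\qquad G=\rho^3\bigl(1+u^2+\tfrac12\rho^6\bigr),
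\end{equation}
and $u$ is a fixed smooth function. In both cases $\kappa=G/\rho$ satisfies $0\leq\rho\,\partial_\rho\log\kappa\leq8$, but it vanishes like $\rho^2$ at $\rho=0$, so we regularize it.

Fix a smooth nondecreasing function $\ell$ with $\ell=\frac12$ near $0$ and $\ell(s)=s$ for $s\geq1$. For small $\delta>0$ put $\kappa_\delta(\cdot,\rho)=\kappa(\cdot,\delta\ell(\rho/\delta))$. Lemma \ref{existence} applies to $\kappa_\delta$, with $q=2$ and $q=10$ respectively. The field $F=\kappa_\delta\nabla U$ equals $GN$ where $\rho\geq\delta$, and $|F|\leq C\delta^{3/2}$ where $\rho\leq\sqrt\delta$. In this section constants may depend on $M$ and on the fixed functions, but not on $\delta$.

\begin{lemma}\label{cutoff}
For each small $\delta$, let $U$ be a smooth function such that $h=\Div F$ satisfies $|h|\leq C$ and $|\nabla h|\leq C(1+|\nabla F|)$. Let $W=w_1X_1+w_2X_2+w_0N$ be smooth on $\{\rho>\delta\}$, with $|w_1|+|w_2|\leq CG^2$ and $|w_0|\leq CG$ where $\rho\leq1$. Then there are smooth functions $\chi:M\to[0,1]$, supported in $\{\rho>\delta\}$ and equal to $1$ on $\{\rho\geq\sqrt\delta\}$, such that
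\[
\int_M\chi\Div W\to0,\qquad\int_M(1-\chi)h^2\to0\qquad\text{as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
Testing the equation with $U$ and using the $L^1$ Poincar\'e inequality gives $\int_M\kappa_\delta\rho^2\leq C\int_M\rho$. Since $\kappa_\delta\geq1/C$ for $\rho\geq1$, we get $\int_M\kappa_\delta\rho^2\leq C$, and so $\nm F_{L^1}\leq C$.

We have $\nabla F=\mathcal A\circ\nabla^2U+O(|F|)$, where $\mathcal A=\kappa_\delta\,\mathrm{Id}+\rho\,\partial_\rho\kappa_\delta\,N\otimes N$ has eigenvalues in $[\kappa_\delta,C\kappa_\delta]$. Hence
\[
\kappa_\delta|\nabla^2U|\leq C(|\nabla F|+|F|),\qquad\tr\bigl((\nabla F)^2\bigr)\geq C^{-1}|\nabla F|^2-C|F|^2 .
\]
The identity $\int_Mh^2=\int_M\bigl(\tr((\nabla F)^2)+\Ric(F,F)\bigr)$ gives $\nm{\nabla F}_{L^2}\leq C(1+\nm F_{L^2})$. Interpolating $L^2$ between $W^{1,2}$ and $L^1$, we conclude that $\nm{\nabla F}_{L^2}\leq C$.

Let $\chi=\chi(\rho)$ vanish for $\rho\leq2\delta$ and equal $1$ for $\rho\geq\sqrt\delta$, with $|\chi'|\leq C/(\rho|\log\delta|)$. On the support of $\nabla\chi$,
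\[
G|\nabla\chi|\leq\frac{C(1+|\nabla F|)}{|\log\delta|},\qquad|W|\leq CG(1+|\nabla F|).
\]
Thus $|\int_M\chi\Div W|\leq C/|\log\delta|$. Likewise,
\[
\int_M(1-\chi)h^2=-\int_M\bigl\la F,\nabla((1-\chi)h)\bigr\ra\leq C\delta^{3/2}+\frac C{|\log\delta|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{surface-estimate}]
We use the first relation in \eqref{two-fluxes}. Fix a smooth $f:M\to[0,1]$ with mean $v\in(0,1)$. For $k>0$ put
\[
e=kf-\frac{1-f}k,\qquad j=k-\frac1k .
\]
We first find $k$ and $U$ such that
\begin{equation}\label{fixed-point}
\Div F=h:=e+j\psi,\qquad\psi=\frac{|F|^2}{1+|F|^2}.
\end{equation}
Given a continuous $\psi_0:M\to[0,1]$, define $k$ by
\[
k^2=\frac{1-v+\int_M\psi_0}{v+\int_M\psi_0}\in\Bigl[\frac{1-v}2,\frac2v\Bigr].
\]
Then $e+j\psi_0$ has mean zero, and Lemma \ref{existence} solves $\Div F=e+j\psi_0$. The map $\psi_0\mapsto|F|^2/(1+|F|^2)$ is compact by the $C^{1,\alpha}$ bound, and continuous by this bound and uniqueness. Schauder's fixed point theorem gives a solution of \eqref{fixed-point}, which is smooth by bootstrapping.

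On $\{\rho>\delta\}$ put $\theta=1/(1+G^2)=1-\psi$ and
\[
w_1=2\psi,\qquad w_2=\tfrac12G^2,\qquad W=w_1X_1+w_2X_2-(2e\theta+j\psi)F .
\]
Since $\rho\,dG/d\rho=G(1+2\theta)$, we have $\rho w_2'=w_1+2w_2$, so $\cE\geq0$. Let $Y=(Y_1,Y_2,Y_3)=(Ga,G\tau,N(G))$. Then $Y_1+Y_2+Y_3=h$. Since $2G\theta\leq1$, \eqref{weighted} gives
\begin{equation}\label{surface-divergence}
\Div W\leq-2\psi+\Phi(Y)-(2e\theta+j\psi)h+|\nabla e|,
\end{equation}
where
\[
\Phi(Y)=(1+2\theta)Y_1Y_2+4\theta^2Y_1Y_3+Y_2Y_3+2(2e-j)\theta\psi Y_3 .
\]

We maximize $\Phi$ on the plane $Y_1+Y_2+Y_3=h$. On the parallel plane through the origin, its quadratic part is
\[
-\bigl(4\theta^2Y_1^2+2\theta(2\theta-1)Y_1Y_2+Y_2^2\bigr),
\]
which is negative definite because $|2\theta-1|\leq1$. Put $d=j-e$. The point
\[
Y^*=\Bigl(\frac{e+G^2d}2,\ j\psi,\ \frac{e-G^2d}2\Bigr)
\]
lies on the plane, and all three partial derivatives of $\Phi$ at $Y^*$ equal $2e\theta+j\psi$. So $Y^*$ is the maximum point. By Euler's identity,
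\[
2\Phi(Y^*)=(2e\theta+j\psi)h+(e-d)\psi(\theta e-\psi d).
\]
Expanding, we find $\Phi(Y^*)-(2e\theta+j\psi)h=-e^2-2\psi ed$. Since $1+ed=(k-e)(e+1/k)\geq0$, \eqref{surface-divergence} becomes
\[
\Div W\leq-e^2+|\nabla e| .
\]

Apply Lemma \ref{cutoff}. Where $\chi<1$ we have $e=h+O(\delta^3)$, so $\int_M(1-\chi)e^2\to0$. Passing to a subsequence along which $k$ converges, we obtain
\[
\int_M\Bigl(kf-\frac{1-f}k\Bigr)^2\leq\Bigl(k+\frac1k\Bigr)\int_M|\nabla f| .
\]
Now let $f\to1_E$ with $\mu(E)=v$. The numbers $k$ stay in a compact subset of $(0,\infty)$. Hence, for some $k>0$,
\[
P(E)\geq\frac{k^2v+k^{-2}(1-v)}{k+1/k}=\frac{1+w^2+2w(1-2v)}{2\sqrt{1-w^2}},\qquad\text{where }k^2=\frac{1-w}{1+w}.
\]
Define $I_*(v)=\frac12(1-z^2)^{3/2}$ for $v=\frac14(2+3z-z^3)$. Then $I_*'(v)=-2z/\sqrt{1-z^2}$, so $I_*$ is concave. The last fraction, as a function of $v$, is the tangent line of $I_*$ at the point $z=w$. Therefore $P(E)\geq I_*(v)$, whichever $k$ occurred.

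Undoing the rescaling multiplies perimeters by $\sqrt2$, which proves \eqref{surface-estimate}. Finally, on the round $4$-sphere of radius $R$, a cap of measure $\frac14(2+3z-z^3)$ has perimeter $\frac3{4R}(1-z^2)^{3/2}$. This equals the right-hand side of \eqref{surface-estimate} when $R^{-2}=8/9$.
\end{proof}

\begin{proof}[Proof of \eqref{sobolev}]
We may assume that $\int_Mu^4=1$. In the rescaled metric we must show that
\begin{equation}\label{sobolev-normalized}
\int_M|\nabla u|^2\geq1-\int_Mu^2=\frac12\int_M(u^2-1)^2 .
\end{equation}
Use the second relation in \eqref{two-fluxes}, and solve $\Div F=h:=u^4-1$. On $\{\rho>\delta\}$ put
\[
R=\rho^3,\qquad S=\Div(RN)=Ra+R\tau+N(R),\qquad\xi=N(R)+\tfrac12S .
\]
The weights $w_1=R^2$ and $w_2=\frac14R^2$ satisfy $\rho w_2'=w_1+2w_2$. By Lemma \ref{divergence-lemma},
\begin{align*}
\Div(w_1X_1+w_2X_2)&\leq-R^2+\tfrac32R^2a\tau+2RaN(R)+\tfrac12R\tau N(R)\\
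&=-R^2+\tfrac32Ra(S-Ra)+\tfrac12N(R)(S-N(R))\\
&\leq-R^2+S\xi-\tfrac12\xi^2 .
\end{align*}
For either sign,
\begin{equation}\label{both-signs}
\Div\bigl((u^2\pm1+\tfrac12R^2)RN\bigr)=(u^2\pm1)S+R^2\xi+2uRN(u).
\end{equation}
Set
\[
\tilde S=S-(u^2-1)-R^2,\qquad\tilde\xi=\xi-(u^2-1),\qquad Z=N(u)+uR .
\]
With the plus sign in \eqref{both-signs}, the equation $\Div F=u^4-1$ reads
\[
(1+u^2)\tilde S+R^2\tilde\xi=-2uRZ .
\]
Squaring gives $4(1+u^2)R^2\tilde S\tilde\xi\leq4u^2R^2Z^2$, and so $\tilde S\tilde\xi\leq Z^2$. Let
\[
W=w_1X_1+w_2X_2-(u^2-1+\tfrac12R^2)RN .
\]
With the minus sign in \eqref{both-signs}, we obtain
\[
\Div W\leq\tilde S\tilde\xi-Z^2-\tfrac12\tilde\xi^2+N(u)^2-\tfrac12(u^2-1)^2\leq|\nabla u|^2-\tfrac12(u^2-1)^2 .
\]
Since $(u^2-1)^2\leq h^2$, Lemma \ref{cutoff} gives \eqref{sobolev-normalized}.
\end{proof}

\section{Optimality}\label{sec-examples}

\begin{lemma}\label{examples}
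Let $n\geq2$, $b>0$ and $\eps>0$. There are a compact K\"ahler $n$-fold $M$ with $\HSC\geq2$ and a smooth function $t:M\to[0,1]$ such that $t_*\mu$ is proportional to $(1+bt)^{n-1}dt$ and
\[
|\nabla t|^2\leq2t(1-t)+\eps .
\]
\end{lemma}

\begin{proof}
On $(\CP^k,c\,\omega_{\FS})$, the function $m=1-|z_0|^2/|z|^2$ has distribution $km^{k-1}dm$ and satisfies $|\nabla m|^2=2m(1-m)/c$. Moreover, $cm$ is a moment map for a holomorphic isometric circle action that is free on $\{0<m<1\}$. Consider
\[
Y=(\CP^n,c_1\omega_{\FS})\times(\CP^1,c_2\omega_{\FS})\times(\CP^1,c_3\omega_{\FS}),
\]
with the corresponding functions $m_1,m_2,m_3$. For small $\delta>0$ and a large integer $l$, take
\[
c_3=1-\delta,\qquad c_2=\frac{(1-2\delta)c_3}l,\qquad c_1=\frac{2+b}b\,c_2 .
\]
Choose $l$ so that $c_1+c_2\leq\delta$. By the Cauchy--Schwarz inequality, $Y$ has $\HSC\geq2/(c_1+c_2+c_3)\geq2$. The set
\[
\Sigma=\Bigl\{m_1=\frac{1+bm_2}{2+b},\quad m_3=\delta+(1-2\delta)m_2\Bigr\}
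\]
is a level set of the moment map $(c_1m_1-c_2m_2,\ c_3m_3-lc_2m_2)$ of a $2$-torus action. The action is free on $\Sigma$, because $0<m_1,m_3<1$ there. Let $M$ be the K\"ahler quotient, and let $t$ be the function induced by $m_2$.

K\"ahler reduction does not decrease holomorphic sectional curvature \cite{Kob87}. Indeed, moment maps have $J$-invariant Hessians, so the second fundamental form of $\Sigma$ satisfies $\mathrm{II}(X,X)=\mathrm{II}(JX,JX)$ and $\mathrm{II}(X,JX)=0$ for horizontal $X$. The formulas of Gauss and O'Neill then give $\HSC\geq2$ on $M$.

By the Duistermaat--Heckman formula \cite{DH82}, the density of $t_*\mu$ is proportional to the density $nm_1^{n-1}$ of $(m_1,m_2,m_3)$ along the segment defining $\Sigma$. Finally, $t=(m_3-\delta)/(1-2\delta)$ on $\Sigma$. Hence
\[
|\nabla t|^2\leq\frac{2m_3(1-m_3)}{c_3(1-2\delta)^2}\leq2t(1-t)+\eps
\]
when $\delta$ is small.
\end{proof}

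\begin{proof}[Proof of the optimality statements]
By the coarea formula, the perimeter of $E=\{t<t_1\}$ is at most the density of $t_*\mu$ at $t_1$ times $\sqrt{2t_1(1-t_1)+\eps}$.

For Theorem \ref{MainTheoremA}, take $b=(1+1/v)^{1/n}-1$ and $t_1=(2^{1/n}-1)/b<1$. The density is $nbv(1+bt)^{n-1}$, so $\mu(E)=v$. Since $nbt_1\leq1$ and $nb\leq\Lambda_n(v)+1\leq3\Lambda_n(v)$,
\[
\limsup_{\eps\to0}P(E)\leq2nbv\sqrt{2t_1}\leq v\sqrt{8nb}<5v\sqrt{\Lambda_n(v)} .
\]

For Theorem \ref{MainTheoremB}, let $-1<z<0$, and take $n=2$, $b=-2z/(1+z)$ and $t_1=(1+z)/2$. The density is $1-z(2t-1)$. Therefore
\[
\mu(E)=\frac{2+3z-z^3}4,\qquad\limsup_{\eps\to0}P(E)\leq\frac{(1-z^2)^{3/2}}{\sqrt2}.
\]
The case $z>0$ follows by taking complements. For $z=0$ we use the products
\[
(\CP^1,(1-\eps)\omega_{\FS})\times(\CP^1,\eps\,\omega_{\FS})
\]
from \cite{WY25,FWY26}. They have $\HSC\geq2$, and a hemisphere in the first factor gives $I_M(\frac12)\leq(2(1-\eps))^{-1/2}$.

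For Theorem \ref{MainTheoremC}, suppose that \eqref{sobolev} holds with a constant $C'$ in place of $\frac12$. Expanding at $u=1$ to second order gives $C'\lambda_1\geq2$. The same products have $\lambda_1=4/(1-\eps)$ for small $\eps$, so $C'\geq\frac12$.
\end{proof}

\end{document}
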